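\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\g}{{\mathfrak g}}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\gb}{{\mathfrak b}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\End}{{\rm End}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{The non-stationary affine Toda equation and $q$-Whittaker polynomials:
The scattering matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

{\bf Abstract.} We find the transition probabilities of the quantum affine Toda
system whose coupling grows exponentially in time, for every simple Lie algebra
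and every $\hbar>0$. The system is asymptotically complete at both ends. Up to
the phases of the incoming and outgoing states, its scattering matrix is the
$q$-Whittaker transform.

\vskip 3mm
Let $\g$ be a simple Lie algebra of rank $\ell$, $W$ its Weyl group, and $K$ the
corresponding simply connected compact group. Let $\ga$ be the real span of the
coroots, identified with its dual by a positive invariant form. Denote by
$\alpha_1,\dots,\alpha_\ell$ the simple roots and by $\alpha_0$ the lowest root.
Then $\sum d_j\alpha_j=0$ with $d_0=1$, and $h=\sum d_j$ is the Coxeter number.
The {\it non-stationary affine Toda equation} is the Schr\"odinger equation in
$L^2(\ga)$
\begin{equation}\label{toda}
i\hbar\,\partial_t\psi=H(t)\psi,\qquad
H(t)=\frac{p^2}{2}+e^{2t}\sum_{j=0}^{\ell}d_j\,e^{2(\alpha_j,x)},\qquad
p=-i\hbar\nabla .
\end{equation}
Let $U(t,t')$ be its propagator.

As $t\to-\infty$ the walls of the potential move apart. A free particle does not
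feel them if its velocity lies in the simplex
$$
\cA=\{v\in\ga~|~1+(\alpha_j,v)>0,\ j=0,\dots,\ell\}.
$$
We view $L^2(\cA)\subset L^2(\ga)$ as the space of states with momentum in $\cA$.

As $t\to+\infty$ the particle is trapped near $x=0$. After the dilation
$(D_tu)(x)=e^{\ell t/4}u(e^{t/2}x)$ it becomes, to the leading order, a system
of $\ell$ harmonic oscillators. They are labelled by the nodes of the Dynkin
diagram, see Section 2.2. So the oscillator states $|\lambda\ra$ are labelled by
dominant weights, the occupation numbers being
$\lambda_j=(\lambda,\alpha_j^\vee)$.

The {\it connection problem} asks how these two descriptions of a solution are
related. To state the answer, set
$$
q=e^{-4\pi\hbar/h},\qquad q_\alpha=q^{(\alpha,\alpha)/2},\qquad q_j=q_{\alpha_j},
$$
$$
z(v)=\exp\Bigl(-\frac{2\pi i}{h}(v+\rho^\vee)\Bigr)\in K,\qquad
\Delta(z)=\prod_{\alpha}(z^\alpha;q_\alpha)_\infty .
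$$
The product is over all roots. Let $P_\lambda$ be the $q$-Whittaker polynomials,
that is, the orthogonal polynomials for the weight $\Delta$.

\begin{theorem}\label{main}
a) The strong limit ${\bf W}=\lim_{t\to-\infty}U(0,t)e^{-itp^2/2\hbar}$ exists on
$L^2(\cA)$, and is a unitary operator from $L^2(\cA)$ onto $L^2(\ga)$.

b) For each dominant weight $\lambda$, the line spanned by $U(0,t)D_t|\lambda\ra$
has a limit as $t\to+\infty$. Unit vectors $\psi_\lambda$ on the limiting lines
form an orthonormal basis of $L^2(\ga)$.

c) For a suitable choice of the phases of the $\psi_\lambda$ there is a real
function $\theta(v)$, independent of $\lambda$, such that
\begin{equation}\label{answer}
({\bf W}^{-1}\psi_\lambda)(v)=e^{i\theta(v)}
\left(\frac{\Delta(z(v))}{|W|\,{\rm vol}\,\cA}
\prod_{j=1}^\ell(q_j^{\lambda_j+1};q_j)_\infty\right)^{1/2}P_\lambda(z(v)).
\end{equation}
\end{theorem}

The squared modulus of (\ref{answer}) is the probability density of the initial
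velocity of a solution which ends in the state $|\lambda\ra$. The phase $\theta$
drops out of it, and we do not compute $\theta$.

\vskip 3mm
{\it Example}. Let $H=p^2/2+2e^{2t}\cosh 2x$. Then $\cA=(-1,1)$ and
$q_1=e^{-\pi\hbar}$. Put $\vartheta=\pi(v+1)/2$. The density for the $n$-th
oscillator level is
$$
\tfrac14\,(q_1^{n+1};q_1)_\infty\,|(e^{2i\vartheta};q_1)_\infty|^2\,
H_n(\cos\vartheta\,|\,q_1)^2,
$$
where $H_n$ is the continuous $q$-Hermite polynomial.

\vskip 3mm
Equation (\ref{toda}) is the equation for Whittaker functions of an affine Lie
algebra at a non-critical level \cite{E}, \cite{DKT}; the shifted level is
imaginary here. Its series solutions at $t=-\infty$ are instanton partition
functions \cite{B}. Its classical limit is the radial Toda equation. The
classical connection problem was solved for $\mathfrak{sl}_2$, where it concerns
Painlev\'e III, see \cite{FIKN}. For a one-dimensional reduction of the case
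$\mathfrak{sl}_3$ see \cite{GIKMO}, and for the global solutions of type $A$ with
the opposite sign of the potential see \cite{GIL}. The quantum problem is an
instance of the question, raised in \cite{GT} for the Virasoro algebra, of
relating the bases of irregular conformal blocks attached to different
degenerations. In rank one, formal expansions of such blocks at infinity were
proposed in \cite{GMS}. We know of no published formula for the transition
probabilities of (\ref{toda}).

\vskip 3mm
We find the scattering matrix as an intertwiner. First we make the representation
ring of $K$ act on the solutions of (\ref{toda}) by bounded operators. They are
analytic versions of Verlinde's loop operators \cite{V}, whose use for irregular
blocks was suggested in \cite{GT}. At $t=-\infty$ a representation $V$ acts by
multiplication by its character $\chi_V(z(v))$. At $t=+\infty$ it sends the
vacuum to a combination of the states $|\nu\ra$, where $\nu$ is a weight of $V$,
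and its vacuum expectation is a coefficient in Macdonald's identity. These
facts force formula (\ref{answer}). The use of a flat connection to solve a time
dependent Schr\"odinger equation is in the spirit of \cite{SY}.

\vskip 3mm
Section 2 contains the definitions and the estimates which do not use
integrability. The loop operators are constructed in Section 3. In Section 4 we
compute them at large time and prove Theorem \ref{main}. The known facts about
$q$-Whittaker polynomials which we need are listed in Section 5.

\section{The affine Toda system}

\subsection{Basic definitions}

Throughout the paper
$$
r=e^t,\quad \eps=r^{-1/2},\quad L=\frac{2\pi}{h},\quad \kappa=\frac{2\hbar}{h},
\quad \sigma=\exp(iL\rho^\vee)\in K,\quad Y_j=r\,e^{(\alpha_j,x)} .
$$
So $q=e^{-2\pi\kappa}$. Braces denote the anticommutator. Write
$$
H=p^2/2+\sum d_jY_j^2=p^2/2+r^2(h+\cV(x)).
$$
The function $\cV$ is convex, vanishes at $0$, and satisfies
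$\cV\geq{\rm const}\,|x|^2$. Each of its derivatives is $O(1+\cV)$. Therefore
$H(t)$ is selfadjoint on the fixed domain
$\cD=\{\psi\in L^2~|~p^2\psi,\ \cV\psi\in L^2\}$, with the core $C_c^\infty$. By
Kato's theorem \cite{Ka} there is a unitary propagator, and a solution starting
in $\cD$ is continuous in $\cD$ and continuously differentiable in $L^2$.

Let $*$ be the antilinear anti-involution of $\g$ equal to $-1$ on ${\rm Lie}\,K$.
Every finite dimensional representation is given a Hermitian form for which $*$
is the adjoint. Choose root vectors $e_j$ for $\alpha_0,\dots,\alpha_\ell$ with
$(e_j,e_j^*)=d_j$, and set $\Lambda=\sum e_j$. Then
$$
[e_j,e_k^*]=\delta_{jk}d_j\alpha_j,\qquad [\Lambda,\Lambda^*]=0,\qquad
\sigma e_j\sigma^{-1}=e^{iL}e_j .
$$

\subsection{The oscillators}

We recall some classical facts \cite{Ko}, \cite[Ch.~V, \S6]{Bo}. Their relation
to the normal modes of the Toda system is due to \cite{Fr} and \cite{FLO}.

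The fixed subalgebra of $\sigma$ is $\ga\otimes{\mathbb C}$. The element $\Lambda$
is regular semisimple. Let $\gb$ be the selfadjoint part of its centraliser. Then
$\sigma$ acts on $\gb$ as a Coxeter element, and so has no non-zero fixed vectors
there. The elements
$$
\xi(\ph)=e^{i\ph}\Lambda+e^{-i\ph}\Lambda^*\in\gb
$$
span its Coxeter plane, and $\xi(\ph+L)=\sigma\xi(\ph)\sigma^{-1}$. Multiplying
all $e_j$ by a common phase, we may assume that $\xi(\ph)$, $0\le\ph\le L$, is
regular except at $\ph_1=L/4$ and $\ph_2=3L/4$.

For $\ph_1<\ph<\ph_2$ the point $\xi(\ph)$ stays in one chamber. Let
$\beta_1,\dots,\beta_\ell$ be its simple roots, numbered so that an inner
automorphism takes $\alpha_j$ to $\beta_j$. They split into two sets $I_1,I_2$
of pairwise orthogonal roots, and the roots vanishing at $\xi(\ph_k)$ are
$\pm\beta_j$, $j\in I_k$. (For $\mathfrak{sl}_2$ the plane is a line, and we
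take $I_2=\emptyset$.) Let $s_k$ be the product of the reflections in $\beta_j$,
$j\in I_k$. Comparing the chambers of $\xi(0)$ and $\xi(L)$, we get
$\sigma=s_2s_1$ on $\gb$.

For a root $\beta$ of $\gb$ set
$$
g_\beta(\ph)=(\beta,\xi(\ph)),\qquad m_\beta=2|(\beta,\Lambda)|,\qquad
\mbox{so that}\quad g_\beta^2+g_\beta'^{\,2}=m_\beta^2 .
$$
Each $\sigma$-orbit of roots has $h$ elements. For exactly one of them $g_\beta$
passes downwards through zero on $(0,L)$. Thus the orbits are represented by
$$
\gamma_j=-\beta_j\quad(j\in I_1),\qquad \gamma_j=\beta_j\quad(j\in I_2).
$$

Choose root vectors with $f_\beta^*=f_{-\beta}$ and $[f_\beta,f_{-\beta}]=\beta$.
Conjugation by $D_t$ amounts to the substitution $x=\eps y$, $p=\eta/\eps$.
Since $\ga\perp\gb$, the $\ga$-valued operators $y,\eta$ can be written as
$y=\sum y_\beta f_\beta$ and $\eta=\sum\eta_\beta f_\beta$. The pairs
$(y_\beta,\eta_\beta)$ from one orbit differ by a phase. The projection onto
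$\ga\otimes{\mathbb C}$ is the average over the powers of $\sigma$. It follows
that $[y_\beta,\eta_\gamma]$ is symmetric in $\beta,\gamma$, vanishes unless
$-\gamma$ is in the orbit of $\beta$, and equals $i\hbar/h$ if $\gamma=-\beta$.
Set
$$
c_\beta=\eta_\beta-im_\beta y_\beta,\qquad
N_j=\frac{c_{\gamma_j}^*c_{\gamma_j}}{\kappa m_{\gamma_j}} .
$$
Then $[c_\beta,c_\beta^*]=\kappa m_\beta$, and the $c_{\gamma_j}$ are a complete
set of independent annihilation operators. Since
$h+\cV(x)=(e^{2\,{\rm ad}\,x}\Lambda,\Lambda^*)$, the quadratic part of $\cV(y)$
is $\cV_2=\frac12\sum m_\beta^2y_\beta y_{-\beta}$. Hence
$$
H_0:=\eta^2/2+\cV_2=\hbar\sum_j m_{\gamma_j}(N_j+1/2).
$$
By definition $|\lambda\ra$ is a unit vector on which $N_j=\lambda_j$ for all $j$.

\subsection{The two ends}

\begin{lemma}\label{wave}
The limit ${\bf W}$ exists on $L^2(\cA)$ and is an isometry.
\end{lemma}

{\bf Proof}. Let $u_t$ be a free wave packet whose Fourier transform is in
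$C_c^\infty(\cA)$. Take $\chi\in C_c^\infty(\cA)$ equal to $1$ near the support of
this Fourier transform, and put $\tilde u_t=\chi(x/t)u_t$. By non-stationary
phase, $u_t$ and $\nabla u_t$ are $O(|t|^{-\infty})$ in $L^2$ on the set where
$\chi(x/t)\neq1$. On the support of $\tilde u_t$ all $Y_j$ are exponentially small
as $t\to-\infty$. So $\tilde u_t$ solves (\ref{toda}) up to an integrable error.
This proves the lemma.

\begin{lemma}\label{vacuum}
The line spanned by $U(0,t)D_t|0\ra$ has a limit as $t\to+\infty$.
\end{lemma}

{\bf Proof}. Let $\Gamma=(x\cdot p+p\cdot x)/2$. After conjugation by $D_t$ the
Hamiltonian becomes
$$
hr^2+\eps^{-2}H_0+\eps^{-1}\cV_3+\cV_4+\Gamma/2+O(\eps).
$$
Here $\cV_k$ are the Taylor terms of $\cV$, and the remainder is $O(\eps)$ on each
Hermite function. Let $E_0$ be the lowest eigenvalue of $H_0$. Since $\cV_3$ is
odd, we can solve
$$
(E_0-H_0)u_1=\cV_3|0\ra,\qquad
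(E_0-H_0)u_2=\cV_3u_1+(\cV_4+\Gamma/2-c)|0\ra
$$
with $u_1$ odd and a suitable real $c$. If $\vartheta'=hr^2+E_0r+c$, then
$e^{-i\vartheta/\hbar}(|0\ra+\eps u_1+\eps^2u_2)$ is a solution up to $O(\eps)$.
This error is integrable in $t$, which proves the lemma.

\vskip 3mm
The next statement says that no solution escapes to high oscillator levels.

\begin{proposition}\label{tight}
For every unit vector $\psi$ and every $\delta>0$ there is a finite set of
weights $\Sigma$ such that
$\sum_{\lambda\in\Sigma}\bigl|\la\lambda|D_t^{-1}U(t,0)\psi\ra\bigr|^2\geq1-\delta$
for all large $t$.
\end{proposition}

{\bf Proof}. We may assume that $\psi\in\cD$ and $t\ge0$. Brackets denote the
expectation in the state $\psi(t)=U(t,0)\psi$. The operator
$$
E=\frac{p^2}{2}+r^2\cV+\frac\Gamma2+\frac{x^2}4
=\frac12\Bigl(p+\frac x2\Bigr)^2+\frac{x^2}8+r^2\cV
$$
is positive and selfadjoint on $\cD$. Its Heisenberg derivative, as a quadratic
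form on $\cD$, is
$$
\dot E=\partial_tE+\frac i\hbar[H,E]=E-\frac{x^2}4
+r^2\Bigl(\cV-\frac12x\cdot\nabla\cV\Bigr).
$$
The last bracket is at most $\cV/2$ by convexity. It is also $O(|x|^3)$ at the
origin, and so is at most ${\rm const}\,\cV^{3/2}$ everywhere. The first bound
gives $\dot E\le 3E/2$, whence $\la E\ra\leq{\rm const}\,r^{3/2}$.

Fix $M\geq1$ and put $u=(Mr+E)^{-1}\psi(t)$. Then $\|u\|\le(Mr)^{-1}$ and
$\la r^2\cV u,u\ra\leq(Mr)^{-1}$. Integration by parts gives
$$
\|r^2\cV u\|\ \geq\ {\rm Re}\,\la(Mr+E)u,r^2\cV u\ra\ \geq\
\|r^2\cV u\|^2-\frac{\hbar^2r^2}4\la(\nabla^2\cV)u,u\ra .
$$
The last term is bounded, since $\nabla^2\cV=O(1+\cV)$. So $\|r^2\cV u\|$ is
bounded uniformly in $M$ and $t$. By the Cauchy--Schwarz inequality,
$\la(r^2\cV)^{3/2}u,u\ra\le{\rm const}\,(Mr)^{-1/2}$. Therefore
$$
\frac d{dt}\Bigl\la\Bigl(1+\frac E{Mr}\Bigr)^{-1}\Bigr\ra
=Mr\,\la(E-\dot E)u,u\ra\ \geq\ -{\rm const}\,(M/r)^{1/2}.
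$$
Integrating from $r=r_0$, we get for all $r\geq r_0$
$$
\Bigl\la\Bigl(1+\frac E{Mr}\Bigr)^{-1}\Bigr\ra\ \geq\
1-{\rm const}\,\frac{r_0^{1/2}}M-{\rm const}\,\Bigl(\frac M{r_0}\Bigr)^{1/2}.
$$
For $M=r_0^{3/4}$ and large $r_0$ the right hand side exceeds $1-\delta/2$.
Finally, $D_t^{-1}ED_t\geq crH_0$ with $c>0$. So the expectation of the compact
operator $(1+cH_0/M)^{-1}$ in the state $D_t^{-1}\psi(t)$ stays above
$1-\delta/2$. This proves the proposition.

\section{Loop operators}

\subsection{A flat connection}

Let $V$ be an irreducible representation with highest weight $\lambda$, and
$C=C_\lambda=(\lambda,\lambda+2\rho)$. We identify $V\otimes V^*$ with $\End V$,
and use the Hilbert--Schmidt form on it. A superscript $(k)$ denotes the action in
the $k$-th tensor factor.

Let $\Omega\in\g\otimes\g$ be the Casimir tensor. It acts on $1\in\End V$ by $-C$.
Write $\Omega=\sum_{k\bmod h}\Omega_k$, where ${\rm Ad}\,\sigma\otimes1$ acts on
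$\Omega_k$ by $e^{ikL}$. Thus $\Omega_0=\sum a_n\otimes a_n$ for an orthonormal
basis $a_n$ of $\ga$. Put $w=e^{i\ph}$, and introduce the trigonometric $r$-matrix
$$
\Theta(\ph)=-\frac\kappa2\sum_{m=0}^{h-1}\cot\frac{\ph-mL}2\;
({\rm Ad}\,\sigma^m\otimes1)\Omega
=i\hbar\Bigl(\Omega_0+2\sum_{k\geq1}w^k\Omega_k\Bigr).
$$
The series converges for $|w|<1$. The operator $\Theta$ is selfadjoint for
$0<\ph<L$, and equals $-\kappa\Omega/\ph+O(1)$ near $0$. Set $X=\sum Y_je_j$ and
$Z=wX^{(1)}+X^{(2)}$. Consider the symmetric operators in
$L^2(\ga)\otimes\End V$
$$
A=\bigl(p+wX+w^{-1}X^*\bigr)^{(1)}+\Theta(\ph),\qquad
B=i(Z^*-Z)-\frac\hbar2\sum_n\bigl(a_n^{(1)}+a_n^{(2)}\bigr)^2 .
$$
They are a Knizhnik--Zamolodchikov version of the Lax pair of \cite{MOP}.

\begin{lemma}\label{flat}
The operators $\partial_\ph+iA$ and $\partial_t+i(H/\hbar+B)$ commute.
\end{lemma}

{\bf Proof}. Clearly $\partial_tA=\partial_\ph B$. We have to show that
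$i[H/\hbar+B,A]=0$. There are no terms of degree $0$ in $Y$, since $\Theta$ has
weight zero. The terms of degree $2$ add up to $(-r^2\nabla\cV+2[X,X^*])^{(1)}=0$.

Invariance of $\Omega$ gives
$[e_j^{(1)},\Omega_{k-1}]+[e_j^{(2)},\Omega_k]=0$. So the series for $\Theta$
telescopes:
$$
[we_j^{(1)}+e_j^{(2)},\Theta]
=i\hbar\bigl(we_j^{(1)}\alpha_j^{(2)}-\alpha_j^{(1)}e_j^{(2)}\bigr).
$$
This, multiplied by $Y_j$, is one of the four terms of degree $1$ containing
$e_j$. The other three are
\begin{align*}
\tfrac i\hbar[\tfrac12p^2,wY_je_j^{(1)}]
&=\tfrac w2\{(\alpha_j,p),Y_j\}\,e_j^{(1)},\\
[Y_j(we_j^{(1)}+e_j^{(2)}),p^{(1)}]
&=-\tfrac w2\{(\alpha_j,p),Y_j\}\,e_j^{(1)}
+i\hbar Y_j\bigl(\tfrac w2\{\alpha_j,e_j\}^{(1)}+\alpha_j^{(1)}e_j^{(2)}\bigr),\\
-\tfrac{i\hbar}2\bigl[\textstyle\sum_n(a_n^{(1)}+a_n^{(2)})^2,wY_je_j^{(1)}\bigr]
&=-i\hbar Y_j\bigl(\tfrac w2\{\alpha_j,e_j\}^{(1)}+we_j^{(1)}\alpha_j^{(2)}\bigr).
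\end{align*}
The sum of the four is zero. The terms containing $e_j^*$ are their adjoints.
This proves the lemma.

\vskip 3mm
The equation $i\partial_\ph\Psi=A\Psi$, $0<\ph<L$, is a symmetric hyperbolic system
with constant leading coefficients. So its propagator $G_t(\ph,\ph')$ is unitary,
preserves $C_c^\infty$, and has a finite propagation speed independent of $t$.

For $\psi\in C_c^\infty(\ga)$ the functions $\ph^{-i\kappa C}\psi\otimes1$ and
$(L-\ph)^{-i\kappa C}\psi\otimes\sigma$ solve this equation up to a bounded error,
near $0$ and near $L$ respectively. Hence the following limit exists.

\begin{definition}
The loop operator $T_V(t)$ in $L^2(\ga)$ is given by
$$
\la T_V(t)\psi,\psi'\ra=\lim_{\delta\to0}
\la G_t(L-\delta,\delta)(\psi\otimes1),\psi'\otimes\sigma\ra .
$$
\end{definition}

Evidently $\|T_V(t)\|\leq\dim V$.

\subsection{Conserved series}

A {\it conserved series} is a family of bounded operators
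$T(t)=U(t,0)T(0)U(0,t)$ which is given on compactly supported functions by
\begin{equation}\label{series}
T(t)=\sum_{{\bf n}\in{\mathbb Z}_{\ge0}^{\ell+1}}Y^{\bf n}\,\tau_{\bf n}(p),\qquad
\tau_{\bf n}\mbox{ entire},\quad
|\tau_{\bf n}(v)|\leq\frac{M^{|{\bf n}|+1}}{|{\bf n}|!}\,e^{M|{\rm Im}\,v|}
\end{equation}
for some $M$. Each $\tau_{\bf n}(p)$ enlarges supports by at most $\hbar M$, so
the series converges. Conserved series form a $*$-algebra. Taking the
{\it constant term} $\tau_0$ is a $*$-homomorphism.

\begin{lemma}
The family $T_V(t)$ is a conserved series.
\end{lemma}

{\bf Proof}. For $X=0$ the propagator $G$ is an entire function of $p$, of norm at
most $\exp({\rm const}\,|\ph-\ph'||{\rm Im}\,p|)$. Expand $G_t$ in the Dyson series
in $wX+w^{-1}X^*$. This is legitimate on compactly supported functions, by the
finite propagation speed. Move all $Y_j$ to the left by the rule
$f(p)Y_j=Y_jf(p-i\hbar\alpha_j)$, and let $\delta\to0$. We obtain (\ref{series}).

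By Lemma \ref{flat} the operator $G=G_t(L-\delta,\delta)$ satisfies on $C_c^\infty$
$$
i\partial_tG=\bigl(H/\hbar+B(L-\delta)\bigr)G-G\bigl(H/\hbar+B(\delta)\bigr).
$$
Now $B(0)$ kills $\psi\otimes1$, and $B(L)$ kills $\psi'\otimes\sigma$. So in the
limit $\delta\to0$ we get
\begin{equation}\label{heis}
i\hbar\frac d{dt}\la T_V\psi,\psi'\ra=\la T_V\psi,H\psi'\ra-\la T_VH\psi,\psi'\ra .
\end{equation}
The integrated form of (\ref{heis}) extends by continuity to $\psi,\psi'\in\cD$.
Hence $\la T_V(t)\psi(t),\psi'(t)\ra$ is constant for any two solutions in $\cD$.
This proves the lemma.

\begin{lemma}\label{symbol}
a) A conserved series is determined by its constant term.

b) The constant term is invariant under the reflections in the walls of $\cA$. In
particular it is periodic with respect to $hQ^\vee$, where $Q^\vee$ is the coroot
lattice.
\end{lemma}

{\bf Proof}. a) Any conserved series $T$ satisfies (\ref{heis}). The monomials
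$Y^{\bf n}$ are linearly independent functions of $(x,t)$. So $T$ commutes with
$i\hbar\partial_t-H$ as a formal series in $Y$. Let
${\sf e}_v=\exp\frac i\hbar((v,x)-v^2t/2)$ and $\beta=\sum n_j\alpha_j$. Then
$$
(i\hbar\partial_t-p^2/2)\,Y^{\bf n}{\sf e}_v=
\bigl(i\hbar(|{\bf n}|+(\beta,v))+\hbar^2\beta^2/2\bigr)Y^{\bf n}{\sf e}_v .
$$
So for generic $v$ equation (\ref{toda}) has a unique formal solution
$\Phi_v={\sf e}_v(1+O(Y))$. By uniqueness $T\Phi_v=\tau_0(v)\Phi_v$. This identity
determines all $\tau_{\bf n}$ by induction on $|{\bf n}|$.

b) Keep only the powers of one $Y_j$ in this identity. Take $v=v_0+u\alpha_j$, where
$v_0$ is real and $1+(\alpha_j,v_0)=0$. The coefficient of $Y_j^{2n}$ in $\Phi_v$ is
a non-zero constant divided by $\prod_{k=1}^n(u-i\hbar k)$. Compare the residues at
$u=i\hbar n$ of the coefficients of $Y_j^{2n}$ on the two sides. We find that
$$
\tau_0(v_0+u\alpha_j)-\tau_0(v_0-u\alpha_j)
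$$
vanishes at $u=i\hbar n$ for all $n\geq1$. After multiplication by $e^{icu}$ with
large $c$ this function is bounded in the upper half plane. Its zeros violate the
Blaschke condition, so it is zero. This proves the lemma.

\subsection{The dynamical KZ equation}

We shall use the following standard estimate, proved by one integration by parts.

\vskip 2mm
{\it Averaging}. Let $\Xi$ be a fixed Hermitian matrix, $M(s)$ a Hermitian matrix
function, and $M^0(s)$ its part commuting with $\Xi$. Then the propagators of
$N\Xi+M$ and $N\Xi+M^0$ over an interval differ by at most
${\rm const}\,N^{-1}\bigl(\sup\|M\|+\int(\|M'\|+\|M\|^2)\,ds\bigr)$.

\vskip 2mm
In this subsection $\xi$ is any regular selfadjoint element of $\g$. Let
$\Omega^\xi$ be the Cartan part of $\Omega$ for the Cartan subalgebra containing
$\xi$. The equation in $\End V$
\begin{equation}\label{dkz}
iF'(s)=\Bigl(\xi^{(1)}-\frac{\kappa\Omega}s\Bigr)F(s),\qquad s\in{\mathbb R}\setminus0,
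\end{equation}
has a unique solution of the form $|s|^{-i\kappa C}$ times an entire function equal
to $1$ at $s=0$. We denote it by $F$. Its values commute with the Cartan
subalgebra.

The next lemma is a form of Toledano Laredo's theorem \cite{TL}, \cite{TLX} that the
holonomy of (\ref{dkz}) trivialises the KZ associator. We prove the case we need.

\begin{lemma}\label{zigzag}
There is a number $k_V\neq0$, independent of $\xi$, such that
$$
\lim_{R\to+\infty}e^{2iR\xi}F(R)F(-R)^*=k_V\cdot1 .
$$
\end{lemma}

{\bf Proof}. Consider the flat unitary system in $V\otimes V^*\otimes V$, for $a,b>0$:
$$
i\partial_a\Phi=\Bigl(\xi^{(1)}-\frac{\kappa\Omega_{12}}a-\frac{\kappa\Omega_{13}}{a+b}\Bigr)\Phi,
\qquad
i\partial_b\Phi=\Bigl(-\xi^{(3)}-\frac{\kappa\Omega_{23}}b-\frac{\kappa\Omega_{13}}{a+b}\Bigr)\Phi .
$$
Given $u,u'\in V$, define a solution $\Phi$ of the first equation and a solution
$\Phi'$ of the second by
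$$
\Phi=a^{-i\kappa C}\bigl(1_{12}\otimes e^{ib\xi}u+O(a)\bigr),\qquad
\Phi'=b^{-i\kappa C}\bigl(e^{-ia\xi}u'\otimes1_{32}+O(b)\bigr).
$$
The defect of $\Phi$ in the second equation solves the first one. It is $O(a)$,
because $\Omega_{13}+\Omega_{23}$ kills $1_{12}\otimes V$. By unitarity it is zero.
So $\Phi$, and likewise $\Phi'$, solves both equations, and $\la\Phi,\Phi'\ra$ is
constant.

Rescaling $(a,b)$ shows that this constant does not change when $\xi$ is
multiplied by a positive number. Hence it equals its value for $\xi=0$. That value
is an invariant form in $u,u'$, and so equals $k_V\la u,u'\ra$ for some $k_V$.

Now evaluate at $a=b=R$. Solve the first equation along $b=R$. For $a<R^{1/2}$ the
term with $\Omega_{13}$ contributes $O(R^{-1/2})$. For $a>R^{1/2}$ averaging replaces
both Casimir tensors by their Cartan parts, with the same error. Treating $\Phi'$
in the same way, we get up to $o(1)$
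$$
\Phi=2^{i\kappa\Omega^\xi_{13}}\,F(R)_{12}\otimes e^{iR\xi}u,\qquad
\Phi'=2^{i\kappa\Omega^\xi_{13}}\,e^{-iR\xi}u'\otimes F(-R)_{32}.
$$
Their scalar product is $\la e^{2iR\xi}F(R)F(-R)^*u,u'\ra$. This gives the limit.

It remains to show that $k_V\neq0$. By averaging, there are non-zero limits
$$
J_\pm=\lim_{s\to\pm\infty}e^{is\xi^{(1)}}|s|^{-i\kappa\Omega^\xi}F(s)
\in\bigoplus_\mu\End V_\mu,
$$
where $V_\mu$ are the weight spaces. We have shown that $J_+J_-^*=k_V$. Choose $\mu$
with $J_+^\mu\neq0$ and with $(\mu,\xi)$ as large as possible. Continue $F$ from
$s>0$ to $s<0$ through the upper half plane; the result is a non-zero multiple of
$F$. The Stokes matrix is block triangular, and adds only exponentials
$e^{-is(\mu',\xi)}$ with $(\mu',\xi)<(\mu,\xi)$. So $J_-^\mu$ is a non-zero multiple
of $J_+^\mu$, and $J_+^\mu(J_-^\mu)^*\neq0$. This proves the lemma.

\subsection{The action of the representation ring}

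\begin{proposition}\label{const}
The constant term of $T_V$ is $k_V\chi_V(z(v))$.
\end{proposition}

{\bf Proof}. The constant term is computed from the matrix equation
$i\Psi'=(v^{(1)}+\Theta)\Psi$. Take a regular $\xi\in hQ^\vee$. By Lemma
\ref{symbol} we may replace a real $v$ by $v+N\xi$ and let the integer $N$ tend to
infinity. This does not change $z(v)$.

Fix $R$. On $(0,R/N]$, in the variable $s=N\ph$, our equation differs from
(\ref{dkz}) by $O(1/N)$. On $[L-R/N,L)$ the same holds after conjugation by
$\sigma^{(1)}$. So the solutions normalised at the two ends arrive at the inner
endpoints as $F(R)$ and $\sigma F(-R)$, up to $o(1)$ and a common phase.

On the middle interval averaging replaces $\Theta$ by
$-\hbar\cot(h\ph/2)\,\Omega_0$, with an error $O(1/R)$. The integral of this
function over the interval is zero. Therefore
$$
\tau_0(v)={\rm tr}\bigl(F(-R)^*\,\sigma^{-1}e^{-iLv}e^{2iR\xi}\,F(R)\bigr)+O(1/R).
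$$
Let $R\to\infty$ and apply Lemma \ref{zigzag}. This proves the proposition.

\vskip 3mm
Let ${\cal R}$ be the complex span of the characters $\chi_\lambda$ of $K$. Set
${\bf T}_{\chi_V}=k_V^{-1}T_V(0)$, and extend this to ${\cal R}$ by linearity.

\begin{theorem}\label{ring}
The map $f\mapsto{\bf T}_f$ is a $*$-representation of ${\cal R}$ by bounded
operators in $L^2(\ga)$. One has ${\bf T}_f{\bf W}={\bf W}f(z(p))$.
\end{theorem}

{\bf Proof}. The first claim follows from Lemma \ref{symbol}a) and Proposition
\ref{const}. For the second, apply (\ref{series}) to the packet $\tilde u_t$ from the
proof of Lemma \ref{wave}. All $Y_j$ are exponentially small within a fixed distance
of its support. So $T_V(t)\tilde u_t-\tau_0(p)\tilde u_t\to0$ as $t\to-\infty$. Apply
$U(0,t)$ and pass to the limit. This proves the theorem.

\section{The scattering matrix}

\subsection{Loop operators at large time}

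We write $\nu\leq\lambda$ for the dominance order on dominant weights. So
$\nu\leq\lambda$ if and only if $\nu$ is a weight of $V$.

\begin{theorem}\label{late}
Let $\tilde T(t)=k_V^{-1}D_t^{-1}T_V(t)D_t$. Then, as $t\to+\infty$:

a) The distance from $\tilde T(t)|0\ra$ to the span of the $|\nu\ra$,
$\nu\leq\lambda$, tends to zero.

b) $\la0|\tilde T(t)|0\ra\longrightarrow\chi_\lambda(\sigma^{-1})\,q^{C_\lambda/2h}$.
\end{theorem}

{\bf Proof}. Below, weights are taken with respect to $\gb$, and elements of $\g$ act
in the first factor of $V\otimes V^*$. Since $X=r\,e^{{\rm ad}\,x}\Lambda$,
conjugation by $D_t$ turns $A$ into
\begin{equation}\label{expand}
A=\eps^{-2}\xi(\ph)+\eps^{-1}A_1+A_2+\Theta+O(\eps),
\end{equation}
$$
A_1=\sum_\beta b_\beta f_\beta,\qquad b_\beta=\eta_\beta+ig'_\beta y_\beta,\qquad
A_2=\tfrac12[y,[y,\xi]] .
$$
All estimates are understood on a fixed finite dimensional space of Hermite
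functions, tensored with $\End V$.

Fix a large $R$, and cut $(0,L)$ into seven intervals: two {\it ends} of length
$R\eps^2$, two {\it crossings} $|\ph-\ph_k|\leq R\eps$, and three {\it regular}
intervals between them. On each one we replace $G_t$ by a unitary model propagator.
Every model maps a finite dimensional space of the above kind into another one,
independent of $R$ and $\eps$. Since $G_t$ is unitary, the errors add up. We write
$o(1)$ for an error which vanishes when first $\eps\to0$ and then $R\to\infty$.

\vskip 3mm
{\it The ends}. In the variable $s=\ph/\eps^2$, the equation at the left end differs
by $O(\eps)$ from (\ref{dkz}) with $\xi=\xi(0)$. At the right end the same holds
after conjugation by $\sigma^{(1)}$. The oscillator state does not change. So we
have to propagate $|0\ra\otimes F(R)$ through the five inner intervals, and then
take the scalar product with $\sigma F(-R)$ in $\End V$.

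\vskip 3mm
{\it The regular intervals}. Set
$$
S_1=-\sum_\beta\frac{b_\beta f_\beta}{g_\beta},\qquad
M=\tfrac12[A_1,S_1]+A_2+\Theta=\sum_\mu M_\mu,\qquad
S_2=\tfrac12S_1^2-\sum_{\mu\neq0}\frac{M_\mu}{(\mu,\xi)} .
$$
Here $M_\mu$ has weight $\mu$ in the first factor. By construction
\begin{equation}\label{homol}
[S_1,\xi]=A_1,\qquad [S_2,\xi]+M_0=A_1S_1+A_2+\Theta .
\end{equation}

We must check that the denominators $(\mu,\xi)$ create no new poles. One has
$$
[b_\gamma f_\gamma,b_\beta f_\beta]=\tfrac12\{b_\gamma,b_\beta\}[f_\gamma,f_\beta]
+\tfrac12[b_\gamma,b_\beta]\{f_\gamma,f_\beta\},\qquad
[b_\gamma,b_\beta]=i(g_\gamma'-g_\beta')[y_\gamma,\eta_\beta].
$$
So a non-zero weight of $M$ which is not a root can come only from the second
term, with $-\gamma$ in the orbit of $\beta$ and $-\gamma\ne\beta$. Then
$(\gamma,\Lambda)=-\zeta(\beta,\Lambda)$ with $|\zeta|=1$ and $\zeta\neq1$. Since
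$i(1+\zeta)/(1-\zeta)$ is real, $g_\gamma'-g_\beta'$ is a constant multiple of
$g_\beta+g_\gamma=(\beta+\gamma,\xi)$. The denominator cancels.

Let $\delta_1$ be the distance from $\ph$ to $\{\ph_1,\ph_2\}$, and $\delta_2$ the
distance to $\{0,L\}$. We conclude that
$$
S_1=O(\delta_1^{-1}),\qquad S_2=O(\delta_1^{-2}+\delta_2^{-1}),\qquad
M_0=O(\delta_1^{-1}+\delta_2^{-1}).
$$
Differentiation in $\ph$ raises the order of each pole by one. Let $u$ solve
\begin{equation}\label{model}
iu'=(\eps^{-2}\xi+M_0)u .
\end{equation}
By (\ref{homol}), the function $(1+\eps S_1+\eps^2S_2)u$ solves the full equation with
the error
$$
O\bigl(\eps\delta_1^{-2}+\eps\delta_2^{-1}+\eps^2\delta_1^{-3}+\eps^2\delta_2^{-2}\bigr).
$$
Its integral over a regular interval is $O(R^{-1}+\eps|\log\eps|)$. Also
$\eps S_1+\eps^2S_2=O(R^{-1})$ there.

To see that (\ref{model}) is an admissible model, we compute $M_0$. Let
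$\cC_\beta=\{f_\beta,f_{-\beta}\}$. Using $[b_\beta,b_\beta^*]=-\kappa g'_\beta$, we get
\begin{equation}\label{M0}
M_0=\Theta^\gb+\sum_{\beta>0}\frac1{g_\beta}
\Bigl(n_\beta\,\beta-\frac\kappa2\,g_\beta'\,\cC_\beta\Bigr),
\end{equation}
where $\Theta^\gb\in\gb\otimes\gb$, and
$$
n_\beta=\tfrac12\{b_\beta,b_\beta^*\}+g_\beta^2\,y_\beta y_{-\beta}
=\frac{m_\beta-g'_\beta}{4m_\beta}\{c_\beta,c_\beta^*\}
+\frac{m_\beta+g'_\beta}{4m_\beta}\{c_{-\beta},c_{-\beta}^*\}.
$$
The second equality uses $g_\beta^2+g_\beta'^{\,2}=m_\beta^2$. Thus $M_0$ is
selfadjoint, and preserves all $N_j$ and the weights of both factors. So on the
regular intervals (\ref{model}) approximates $G_t$ up to $o(1)$.

If the first factor is in the zero weight space $V_0$, then (\ref{model}) is the
Casimir connection \cite{MTL} along the curve $\xi(\ph)$:
\begin{equation}\label{casimir}
u'=\frac{i\kappa}2\sum_{\beta>0}\frac{g_\beta'}{g_\beta}\,\cC_\beta\,u .
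\end{equation}

\vskip 3mm
{\it The crossings}. Put $\ph=\ph_k+\eps s$, $|s|\le R$. In the variable $s$ the
generator is
$$
\eps^{-1}\xi(\ph_k)+s\,\xi'(\ph_k)+A_1(\ph_k)+O(\eps).
$$
Conjugation by $1-\eps\sum b_\beta f_\beta/g_\beta$, evaluated at $\ph_k$ and summed
over the roots with $g_\beta(\ph_k)\neq0$, removes these roots from $A_1$ with an
error $O(\eps)$. For $j\in I_k$ one has $b_{\gamma_j}(\ph_k)=c_{\gamma_j}$. So the
model generator is
\begin{equation}\label{cross}
\eps^{-1}\xi(\ph_k)+s\,\xi'(\ph_k)+
\sum_{j\in I_k}\bigl(c_{\gamma_j}f_{\gamma_j}+c_{\gamma_j}^*f_{-\gamma_j}\bigr).
\end{equation}
It preserves $N_j$ for $j\notin I_k$. For $j\in I_k$, raising $N_j$ by one changes
the weight of the first factor by $-\gamma_j$.

\vskip 3mm
{\it Proof of a)}. Start from the component of $F(R)$ in $\End V_\mu$. The weight of
the second factor never changes. Suppose that $\nu_j$ quanta of the $j$-th
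oscillator are created. Let $\mu'$ be the weight of the first factor between the
crossings, and $\mu''$ its final weight. Then
$$
\mu=\mu'-\sum_{j\in I_1}\nu_j\beta_j,\qquad
\mu''=\mu'-\sum_{j\in I_2}\nu_j\beta_j .
$$
The scalar product with $\sigma F(-R)$ vanishes unless $\mu''=\sigma\mu$, that is
$s_1\mu=s_2\mu''$. This condition reads
$$
\sum_{j\in I_1}\bigl(\nu_j-(\mu',\beta_j^\vee)\bigr)\beta_j=
\sum_{j\in I_2}\bigl(\nu_j-(\mu',\beta_j^\vee)\bigr)\beta_j .
$$
Hence $\nu_j=(\mu',\beta_j^\vee)$ for all $j$. Since $\mu'$ is a weight of $V$, we get
$\nu\leq\lambda$.

\vskip 3mm
{\it Proof of b)}. If $\nu=0$, the above argument gives $\mu=\mu'=\mu''=0$. So we need
the block of the propagator of (\ref{cross}) which maps $|0\ra\otimes V_0$ to itself.
We claim that it is
\begin{equation}\label{BE}
\exp\Bigl(-\frac{\pi\kappa}2\sum_{j\in I_k}\cC_{\beta_j}\Bigr)+o(1).
\end{equation}
This is a case of the Brundobler--Elser formula \cite{BE}; here is a proof.

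On the subspace generated by $|0\ra\otimes V_0$, the operator (\ref{cross}) is the sum
of the commuting operators
$sm_{\gamma_j}N_j+c_{\gamma_j}f_{\gamma_j}+c_{\gamma_j}^*f_{-\gamma_j}$. So it suffices to
treat one $j$ and one irreducible $\mathfrak{sl}_2$-module. Let $\cC$ be the
eigenvalue of $\cC_{\beta_j}$ on its zero weight vector, and $m=m_{\gamma_j}$. The
equation becomes
$$
iu'=\bigl(sm\,{\rm diag}(0,1,2,\dots)+J\bigr)u,
$$
where $J$ is a finite Hermitian tridiagonal matrix with zero diagonal, and
$|J_{01}|^2=\kappa m\,\cC/2$. Its formal solutions are
$e^{-imns^2/2}s^{i\vartheta_n}({\bf e}_n+O(1/s))$, with real $\vartheta_n$ and
$\vartheta_0=\kappa\,\cC/2$.

The one with $n=0$ is recessive in the sector $-\pi<\arg s<-\pi/2$. So the
corresponding true solution has this expansion for $-\pi\leq\arg s<0$. On the ray
$\arg s=0$ it acquires only multiples of the formal solutions with $n>0$. Thus its
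${\bf e}_0$-component is $e^{\pi\vartheta_0}R^{i\vartheta_0}$ at $s=-R$ and
$R^{i\vartheta_0}$ at $s=R$, up to $O(1/R)$. Its other components at $s=-R$ are
$O(1/R)$. This gives (\ref{BE}).

Now observe that (\ref{BE}) is also, up to $o(1)$, the holonomy of (\ref{casimir})
along the half circle from $\ph_k-R\eps$ to $\ph_k+R\eps$ in the lower half plane. So
the five inner intervals together give the holonomy ${\cal H}\in\End V_0$ of
(\ref{casimir}) along a path from $0$ to $L$ passing below the poles. By Lemma
\ref{zigzag},
$$
\lim_{t\to+\infty}\la0|\tilde T(t)|0\ra={\rm tr}_{V_0}(\sigma^{-1}{\cal H}).
$$

The connection (\ref{casimir}) has no poles off the real axis, and the shift
$\ph\mapsto\ph+L$ conjugates it by $\sigma$. So the trace does not change if we move
the path to ${\rm Im}\,\ph=-\infty$. There $g_\beta'/g_\beta\to i$. Since
$\sum_{\beta>0}\cC_\beta=C_\lambda$ on $V_0$, the holonomy tends to the scalar
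$e^{-\kappa LC_\lambda/2}=q^{C_\lambda/2h}$. Finally,
${\rm tr}_{V_0}\,\sigma^{-1}=\chi_\lambda(\sigma^{-1})$, because $\sigma$ fixes no
non-zero weight of $\gb$. This proves the theorem.

\subsection{The scattering matrix as an intertwiner}

{\bf Proof of Theorem \ref{main}}. Let $\psi_0$ be a unit vector on the limiting line
from Lemma \ref{vacuum}. Let $\omega$ be the measure on $\cA$ defined in Section 5. We
regard elements of ${\cal R}$ as functions on $\cA$ by means of $z(v)$. Since $T_V$ is
conserved, Theorem \ref{late}b) and Property {\bf W2} give
$$
\la{\bf T}_f\psi_0,\psi_0\ra=\int_\cA f\,d\omega,\qquad f\in{\cal R}.
$$
By Theorem \ref{ring} and Property {\bf W1}, the map $f\mapsto{\bf T}_f\psi_0$ extends to
an isometry
$$
{\bf I}:L^2(\cA,\omega)\longrightarrow L^2(\ga).
$$
It intertwines multiplication by $f$ with ${\bf T}_f$.

Put $u_\nu(t)=U(0,t)D_t|\nu\ra$. Let ${\cal R}_{\leq\lambda}$ be the span of the
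$\chi_\nu$, $\nu\leq\lambda$. By Theorem \ref{late}a), the distance from any vector of
${\bf I}({\cal R}_{\leq\lambda})$ to the span of the $u_\nu(t)$, $\nu\leq\lambda$, tends to
zero. These two spaces have the same finite dimension. So the orthogonal projection
onto the second converges in norm to the projection onto the first. The same is
true with $\nu<\lambda$ in place of $\nu\leq\lambda$.

Subtracting the projections, we see that the line spanned by $u_\lambda(t)$ converges
to the line spanned by
$$
\psi_\lambda={\bf I}(P_\lambda)/\|P_\lambda\| .
$$
These vectors are orthonormal, because the $u_\lambda(t)$ are. By Proposition
\ref{tight} no unit vector is orthogonal to all of them. This gives b), and shows
that ${\bf I}$ is unitary.

By Theorem \ref{ring}, the isometry ${\bf I}^{-1}{\bf W}:L^2(\cA,dv)\to L^2(\cA,\omega)$
commutes with multiplication by ${\cal R}$. By Property {\bf W1} it commutes with
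multiplication by all bounded measurable functions. So it is itself multiplication
by a function. Being an isometry, it has the form
$e^{-i\theta(v)}(d\omega/dv)^{-1/2}$. The density $d\omega/dv$ is positive, so this
operator is onto. This gives a). Moreover,
$$
{\bf W}^{-1}\psi_\lambda=e^{i\theta}\,(d\omega/dv)^{1/2}\,P_\lambda/\|P_\lambda\| .
$$
Property {\bf W3} turns this into (\ref{answer}). This completes the proof.

\vskip 3mm
{\bf Remark}. The formula in Theorem \ref{late}b) has a probabilistic meaning. For the
solution ending in the vacuum, $z(v)$ is distributed as the conjugacy class of the
Brownian motion on $K$, started at $\sigma^{-1}$ and stopped at the time
$4\pi\hbar/h^2$. Indeed, the two laws give the same expectation to every character.

\section{The $q$-Whittaker polynomials}

Recall that $(a;q)_n=\prod_{k=0}^{n-1}(1-aq^k)$. Define a measure on $\cA$ by
$$
d\omega=\prod_{j=1}^\ell(q_j;q_j)_\infty\;\frac{\Delta(z(v))\,dv}{|W|\,{\rm vol}\,\cA}.
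$$
The {\it $q$-Whittaker polynomial} $P_\lambda$ is the unique element of ${\cal R}$ of
the form $\chi_\lambda+\sum_{\nu<\lambda}a_\nu\chi_\nu$ which is orthogonal in
$L^2(\omega)$ to all $\chi_\nu$ with $\nu<\lambda$. It is the Macdonald polynomial with
the parameters $q_\alpha$, and with all the parameters $t_\alpha$ equal to zero
\cite{M2}.

\begin{proposition}
The following properties hold.

{\bf (W1)} The density of $\omega$ is positive on $\cA$, and ${\cal R}$ is uniformly
dense in the continuous functions on the closure of $\cA$.
$$
\int_\cA\chi_\lambda\,d\omega=\chi_\lambda(\sigma^{-1})\,q^{C_\lambda/2h}.
\leqno{\bf (W2)}
$$
$$
\int_\cA|P_\lambda|^2\,d\omega=\prod_{j=1}^\ell(q_j;q_j)_{\lambda_j}.
\leqno{\bf (W3)}
$$
\end{proposition}

The map $v\mapsto(v+\rho^\vee)/h$ identifies $\cA$ with the fundamental alcove. So
$z(v)$ identifies the closure of $\cA$ with the set of conjugacy classes of $K$. This
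gives {\bf W1}. Property {\bf W3} is the case $t_\alpha=0$ of Macdonald's norm formula,
proved by Cherednik \cite{Ch}; see also \cite{M2}.

Property {\bf W2} is a form of Macdonald's identity \cite{M1} for the affine root
system with the roots $\alpha+n(\alpha,\alpha)\delta/2$, $n\in{\mathbb Z}$:
\begin{equation}\label{mac}
\prod_{j=1}^\ell(q_j;q_j)_\infty\prod_\alpha(q_\alpha z^\alpha;q_\alpha)_\infty
=\sum_{\gamma\in hQ}q^{(\gamma,\gamma+2\rho)/2h}\,\chi_\gamma(z).
\end{equation}
Here $Q$ is the root lattice, and $\chi_\gamma$ is defined for every weight by Weyl's
formula. The passage from (\ref{mac}) to {\bf W2} goes back to Kostant \cite{Ko2}.
Namely, $\chi_\lambda(\sigma)$ is an alternating function of $\lambda+\rho$ for the group
$W\ltimes hQ$, and $\rho$ is the only weight inside the fundamental alcove of this
group. So $\chi_\lambda(\sigma)=\det w$ if $w(\lambda+\rho)\in\rho+hQ$ for some $w\in W$,
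and $\chi_\lambda(\sigma)=0$ otherwise. Hence the right hand side of (\ref{mac}) equals
$\sum_\lambda\chi_\lambda(\sigma)q^{C_\lambda/2h}\chi_\lambda(z)$. Now {\bf W2} follows from
Weyl's integration formula and the orthogonality of characters.

\end{document}
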